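\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\theoremstyle{definition}
\newtheorem*{pf}{\sc Proof}
\numberwithin{equation}{section}
\renewcommand{\thefootnote}{}

\newcommand{\re}{\mathbb{R}}
\newcommand{\po}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf Complete minimal hypersurfaces in $\re^4$ whose
Gauss-Kronecker curvature does not change sign}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnote{{\bf Key words:} Minimal hypersurface, total curvature,
Gauss-Kronecker curvature, catenoid, $\delta$-stability.}

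\begin{abstract}
We show that a complete minimal hypersurface of $\re^4$ has finite
total curvature if its Gauss-Kronecker curvature is not identically
zero and does not change sign near infinity. Nothing is assumed about
topology, properness, volume growth or the size of the curvature. If
the sign is constant on the whole hypersurface, then it is a
catenoid. The proofs rest on two facts: the sign condition implies
$\frac13$-stability, and $\frac13$-stability outside a compact set is
equivalent to finite total curvature.
\end{abstract}

\section{Introduction}

Consider a connected, oriented, immersed hypersurface
$\phi\colon M^n\to\re^{n+1}$, with Gauss map $g\colon M\to S^n_1$ and
shape operator $A=-dg$. Write $k_1,\dots,k_n$ for the eigenvalues of
$A$. Their product $H_n$ is the Gauss-Kronecker curvature; up to
sign, it is the Jacobian of $g$. The integral $\int_M|A|^n\,dM$ is
called the total curvature.

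By theorems of Osserman \cite{O} ($n=2$) and Anderson \cite{A}, a
complete minimal hypersurface of finite total curvature is proper, is
a compact manifold with finitely many points removed, and has a Gauss
map that extends to those points. White \cite{W} and
M\"uller-\v{S}ver\'ak \cite{MS} treated surfaces that need not be
minimal, and do Carmo and Elbert \cite{CE} did the same for $n\ge3$
under a weighted Sobolev condition on $|A|$. In \cite{CE} the Gauss
map is extended when $H_n$ does not change sign near infinity, and a
gap theorem is proved when $H_n$ does not change sign at all. A
similar sign condition is used by Barbosa, Fukuoka and Mercuri
\cite{BFM} to characterize the even-dimensional catenoids among
minimal hypersurfaces of finite geometric type.

In these works the sign condition is added to a finiteness
hypothesis. For $n=2$ it cannot replace that hypothesis, since every
minimal surface has $H_2\le0$. We prove that for minimal
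hypersurfaces of $\re^4$ it can.

To state the result, recall from \cite{A} and \cite{Sc} that each end
of a complete minimal $M^3\subset\re^4$ of finite total curvature is
a graph, over the exterior of a ball in a hyperplane, of a function
\begin{equation}\label{expansion}
u(x)=b+a|x|^{-1}+O(|x|^{-2}).
\end{equation}
By elliptic estimates this expansion can be differentiated. We call
the end {\it catenoidal\/} if $a\neq0$.

\begin{thm}\label{thm1}
Let $\phi\colon M^3\to\re^4$ be a complete orientable minimal
hypersurface with $H_3\not\equiv0$. Suppose there is a compact set
$K$ such that $H_3$ does not change sign in any component of $M-K$.
Then:
\begin{itemize}
\item[\rm i)] $M$ has finite total curvature. In particular, $\phi$
is proper, $M$ is diffeomorphic to a compact manifold minus finitely
many points, and $g$ extends continuously to these points.
\item[\rm ii)] Every end of $M$ is catenoidal.
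\end{itemize}
Conversely, {\rm (i)} and {\rm (ii)} imply that $H_3\ne0$ outside a
compact set.
\end{thm}

\begin{thm}\label{thm2}
Let $\phi\colon M^3\to\re^4$ be a complete orientable minimal
hypersurface such that $H_3$ does not change sign in $M$. Then either
$H_3\equiv0$ or $M$ is a catenoid.
\end{thm}

\noindent{\bf Remark.} Thus the catenoid is the only complete minimal
hypersurface of $\re^4$ whose Gauss map is a local diffeomorphism. It
also follows that $\inf|H_3|=0$ on every complete minimal
hypersurface of $\re^4$, and that a constant $H_3$ must vanish. These
two statements were known when the curvature is bounded
(\cite{ACS}, \cite{Ch}). The case $H_3\equiv0$ contains all cylinders
over minimal surfaces; see \cite{HSV}.

\medskip

We say that $M$ is {\it $\delta$-stable\/} in an open set $U$ if
$$
\delta\int_M|A|^2f^2\,dM\le\int_M|\nabla f|^2\,dM
\qquad\text{for all } f\in C_c^\infty(U).
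$$
By \cite{FS}, this holds if and only if $U$ carries a positive
function $w$ with $\Delta w+\delta|A|^2w\le0$. We will see that $M^3$
is $\frac13$-stable wherever $H_3\neq0$. Theorems \ref{thm1} and
\ref{thm2} are then obtained from the next result.

\begin{thm}\label{thm3}
A complete orientable minimal hypersurface $\phi\colon M^3\to\re^4$
has finite total curvature if and only if it is $\frac13$-stable
outside a compact set. If it is $\frac13$-stable in all of $M$, it is
a hyperplane or a catenoid.
\end{thm}

For $\delta=1$, the equivalence is the theorem of Chodosh and Li
\cite{CL1} on hypersurfaces of finite index. Tam and Zhou \cite{TZ}
showed that the catenoid is $\frac13$-stable and characterized it
under an integral bound on $|A|$. Catino, Mari, Mastrolia and
Roncoroni \cite{CMMR} proved that a $\frac13$-stable $M^3$ is a
catenoid or has one end, and that it is a hyperplane if it is proper
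and $\delta$-stable for some $\delta>\frac13$; see also \cite{HLW}.
We need the limiting constant $\frac13$, and we have the inequality
only near infinity. At this constant the usual bound on the topology
through $L^2$ harmonic forms is not available, and Proposition
\ref{finite} takes its place.

\medskip

\noindent{\bf Remark.} Our theorems concern minimal hypersurfaces of
dimension three, and some restriction on the dimension is necessary.
The helicoid is a counterexample to Theorem \ref{thm1} for $n=2$. For
$n=7$, take a smooth $O(4)\times O(4)$-invariant minimizing
hypersurface asymptotic to the Simons cone \cite{HS}. Its total
curvature is infinite. Its profile curve approaches that of the cone
like a negative power of the distance, so $H_7\ne0$ near infinity. We
do not know what happens for $n=4,5,6$.

\medskip

In Section 2 we derive $\frac13$-stability from the sign of $H_3$.
Section 3 controls the topology at infinity, and Section 4 the volume
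and the curvature of each end. The three theorems are proved in
Section 5.

\section{The sign of $H_3$ and stability}

From now on, $\phi\colon M^3\to\re^4$ is a complete, connected,
orientable minimal hypersurface with induced metric $ds^2$. It is
noncompact and real analytic. At a given point we use an orthonormal
basis that diagonalizes $A$, and we write $A_{ijl}$ for the
components of $\nabla A$. They are symmetric in all indices, and
$\sum_iA_{iil}=0$. We use Simons' identity and the inequality of
Schoen, Simon and Yau \cite{SSY}:
\begin{equation}\label{simons}
\Delta A=-|A|^2A,\qquad
\Delta|A|^{1/3}+\tfrac13|A|^2|A|^{1/3}\ge0\quad\text{where }A\neq0.
\end{equation}

The next proposition gives a supersolution of the same equation. It
is a relative of the results of Lewy \cite{L} and Gleason-Wolff
\cite{GW} on Hessians of harmonic functions in $\re^3$. The algebra
is of the same type as in the Jacobi inequalities for the $\sigma_2$
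equation (\cite{WY}, \cite{SY}), applied here to $A^{-1}$.

\begin{prop}\label{super}
In the open set where $H_3\ne0$, the function
$w=(|H_3|/|A|^2)^{1/3}$ satisfies
$$
\Delta w+\tfrac13|A|^2w\le0.
$$
\end{prop}

\begin{pf}
Choose the normal locally so that $H_3<0$. Set $\mu_i=1/k_i$ and
$$
T=\tr A^{-1}=-\frac{|A|^2}{2H_3}>0 .
$$
Since $w=(2T)^{-1/3}$, we must show that
\begin{equation}\label{goal}
\Delta T\ge|A|^2T+\frac43\,\frac{|\nabla T|^2}{T}\,.
\end{equation}
Differentiating $A^{-1}$ and using \eqref{simons}, we get
$$
T_l=-\sum_i\mu_i^2A_{iil},\qquad
\Delta T=|A|^2T+2\sum_{i,j,l}\mu_i^2\mu_jA_{ijl}^2 .
$$
Minimality gives $\mu_1\mu_2+\mu_1\mu_3+\mu_2\mu_3=0$. Hence the
coefficient of $A_{123}^2$ in the triple sum is
$\sum_{i\ne j}\mu_i^2\mu_j=-3/H_3>0$. The other terms of that sum add
up to $Q_1+Q_2+Q_3$, where $Q_l$ collects those that contain
$A_{11l}$, $A_{22l}$ or $A_{33l}$. So \eqref{goal} follows if
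$3TQ_l\ge2T_l^2$ for each $l$.

Fix $l$ and let $i,j$ be the other two indices. Put
$$
m=\mu_l,\quad p=\mu_i+m,\quad q=\mu_j+m,\quad
X=pA_{iil},\quad Y=qA_{jjl}.
$$
Then $p=-k_j^2/H_3>0$, and likewise $q>0$. Moreover $pq=m^2$ and
$T=p+q-m$. Since $A_{lll}=-A_{iil}-A_{jjl}$,
\begin{align*}
Q_l&=p(\mu_i^2+m^2)A_{iil}^2+q(\mu_j^2+m^2)A_{jjl}^2
     +2m^3A_{iil}A_{jjl}\\
   &=(p+2q-2m)X^2+(2p+q-2m)Y^2+2mXY,\\
T_l&=(2m-p)X+(2m-q)Y.
\end{align*}
Now set $s=p+q$, $d=p-q$, $U=X+Y$, $V=X-Y$. Then $s\ge2|m|$,
$d^2=s^2-4m^2$, $T=s-m$, and
$$
4Q_l=(3s-2m)U^2-2dUV+3(s-2m)V^2,\qquad -2T_l=(s-4m)U+dV.
$$
Expanding, we find that $4(3TQ_l-2T_l^2)$ equals
$$
(7s-13m)\big[(s+2m)U^2+(s-2m)V^2\big]-2(5s-11m)\,d\,UV .
$$
The bracket is at least $2|d\,UV|$. Also $7s-13m\ge|5s-11m|$, because
the difference and the sum of $7s-13m$ and $5s-11m$ are $2(s-m)$ and
$12(s-2m)$. Hence the expression is nonnegative. \qed
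\end{pf}

\begin{lem}\label{lewy}
Assume that $H_3\not\equiv0$ and that $H_3$ does not change sign in a
connected open set $U$. Then $H_3$ has no zeros in $U$.
\end{lem}

\begin{pf}
We may assume $H_3\le0$ in $U$. Suppose first that $H_3(x)=0$ and
$A(x)\ne0$ for some $x\in U$. Near $x$ the eigenvalues $k_1>k_2>k_3$
are smooth, $k_2\ge0$, and $k_2(x)=0$. By \eqref{simons},
$$
\Delta k_2=-|A|^2k_2+2\sum_l\left(\frac{A_{23l}^2}{k_2-k_3}
-\frac{A_{12l}^2}{k_1-k_2}\right).
$$
The two denominators differ by $3k_2$. Furthermore
$A_{22l}=(k_2)_l$ and $A_{233}+A_{112}=-(k_2)_2$, so
$$
\sum_l(A_{23l}^2-A_{12l}^2)
=A_{233}^2-A_{112}^2+A_{223}^2-A_{122}^2=O(|\nabla k_2|).
$$
Thus $\Delta k_2\le C(k_2+|\nabla k_2|)$ near $x$. By the strong
maximum principle, $k_2$ vanishes near $x$. Analyticity then gives
$H_3\equiv0$, a contradiction.

Therefore $H_3<0$ in $U-Z$, where $Z$ is the analytic set $\{A=0\}$.
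We claim that $Z$ contains no surface. On a connected surface in $Z$
the normal would be a constant vector $e$, and the harmonic function
$\langle\phi,e\rangle$ would have zero gradient there. By unique
continuation $M$ would be a hyperplane, which is excluded. Hence $Z$
is a countable union of curves and points, and so it is polar.

The function $w$ of Proposition \ref{super} is positive and
superharmonic in $U-Z$. Since $w\le|A|^{1/3}$, it extends
continuously by zero to $Z\cap U$. Closed polar sets are removable
for bounded superharmonic functions, so the extension is
superharmonic in $U$. The minimum principle now shows that
$Z\cap U=\emptyset$. \qed
\end{pf}

\section{The topology at infinity}

In this section and the next, $M$ is assumed to be $\frac13$-stable
outside a compact set.

\begin{lem}\label{strict}
There are a compact set $K$ and a smooth function $w>0$ on $M$ such
that $\Delta w+\frac13|A|^2w<0$ in $M-K$.
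\end{lem}

\begin{pf}
By \cite{FS} there is a smooth $w>0$ on $M$ for which the weak
inequality holds outside a compact set $K$. We may assume that the
interior of $K$ contains a small closed ball $B$. The operator
$\mathcal Lf=w^{-2}\dv(w^2\nabla f)$ has a positive Dirichlet Green
function in $M-B$. Summing the potentials of countably many bump
functions with small coefficients, we obtain a smooth $f>0$ with
$\mathcal Lf<0$ in $M-B$. Now
$$
\Delta(wf)+\tfrac13|A|^2wf
=f\big(\Delta w+\tfrac13|A|^2w\big)+w\,\mathcal Lf .
$$
So it suffices to replace $w$ by $wf$, modified inside $K$. \qed
\end{pf}

Fix such $K$ and $w$. The Gauss equation gives
$\Ric=-A^2\ge-\frac23|A|^2$. Hence the least eigenvalue $\Ric_{\min}$
satisfies
$$
\kappa:=\Ric_{\min}-2\Delta w/w>0\qquad\text{in }M-K .
$$
We use the metric $d\tilde s^2=w^4ds^2$, which need not be complete,
and mark its quantities with a tilde. The following computation is
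well known; compare \cite{ENR} and \cite{CMMR}.

\begin{lem}\label{index}
Let $\gamma\colon[-L,L]\to M$ be parametrized by the arc length of
$ds^2$. Assume that it minimizes the length $\tilde\ell$ among nearby
curves with the same endpoints. Then, for every Lipschitz function
$\eta$ with $\eta(\pm L)=0$,
$$
\int\kappa(\gamma)\,\eta^2\,ds\le2\int(\eta')^2\,ds .
$$
\end{lem}

\begin{pf}
Put $u=2\log w$, so that $\Delta u=2\Delta w/w-\frac12|\nabla u|^2$.
The curve is a geodesic of $e^{2u}ds^2$, so
$\nabla_{\gamma'}\gamma'$ is the normal part of $\nabla u$. The
formula for a conformal change then gives
$$
\widetilde{\Ric}(\gamma',\gamma')=\Ric(\gamma',\gamma')-u''-\Delta u .
$$
Sum the second variation over a parallel normal frame, with
coefficient $e^{u/2}\eta$. Integrating the term in $u''$ by parts, we
get
\begin{align*}
0&\le\int 2\big(\eta'+\tfrac12u'\eta\big)^2
 +\big(u''+\Delta u-\Ric(\gamma',\gamma')\big)\eta^2\,ds\\
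 &=\int2(\eta')^2
 +\big(\tfrac12(u')^2+\Delta u-\Ric(\gamma',\gamma')\big)\eta^2\,ds .
\end{align*}
The last coefficient of $\eta^2$ is at most $-\kappa$. \qed
\end{pf}

Let $H^1_c(M)$ be the first de Rham cohomology group with compact
supports. A nonzero class produces long minimizing curves by a
calibration argument familiar from weak KAM theory. These curves may
cross $K$, where $\kappa$ has no sign. We use the Borsuk-Ulam theorem
to select a class for which they do not.

\begin{prop}\label{finite}
The space $H^1_c(M)$ is finite-dimensional.
\end{prop}

\begin{pf}
Let $K_1$ be a compact neighborhood of $K$. Choose $\delta>0$ and
finitely many convex $\tilde s$-balls $B_j$, with centers $x_j$ and
radius $3\delta$, such that the concentric balls of radius $\delta$
cover $K_1$. In each $B_j$ choose a finite $\delta/4$-dense set, and
join its points to $x_j$ by segments. Call all these segments
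$\sigma_1,\dots,\sigma_m$. We will show that $\dim H^1_c(M)\le m$.

Suppose not. Then there is an $(m+1)$-dimensional space $\mathcal V$
of closed, compactly supported $1$-forms that injects into
$H^1_c(M)$. Let $S$ be a compact set containing their supports and
the balls $B_j$. Let $L$ be a large number, to be fixed in terms of
$S$. Take a compact connected smooth domain $\Omega\supset S$ whose
boundary is at $ds^2$-distance greater than $L$ from $S$. For
$\omega\in\mathcal V$ set
$$
\Lambda(\omega)=\inf_f\|\omega+df\|,
$$
where $\|\cdot\|$ is the essential supremum of the $\tilde s$-norm
and $f$ runs over the Lipschitz functions that vanish outside
$\Omega$. By the Arzel\`a-Ascoli theorem the infimum is attained, so
$\Lambda$ is a norm on $\mathcal V$. The forms $\omega+df$ have
Lipschitz local primitives and can be integrated along curves.

\smallskip

{\it Step 1. There are $\omega\neq0$ and $f$ such that
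$\theta=\omega+df$ satisfies $\|\theta\|=\Lambda(\omega)$ and
$\int_{\sigma_i}\theta=0$ for all $i$.}

Let $S^m$ be a Euclidean unit sphere of $\mathcal V$ and let $\ve>0$.
The inequality $\|\omega+df\|<\Lambda(\omega)+\ve$ is open in
$\omega$ and convex in $f$. A partition of unity on $S^m$ therefore
gives a continuous family $f_\omega$ of solutions. Replacing
$f_\omega$ by $(f_\omega-f_{-\omega})/2$, we make the family odd. By
the Borsuk-Ulam theorem, the odd map
$$
S^m\to\re^m,\qquad
\omega\mapsto\Big(\int_{\sigma_i}(\omega+df_\omega)\Big)_{i=1}^m ,
$$
has a zero. Letting $\ve\to0$ along a subsequence proves Step 1.

\smallskip

Fix these $\omega$ and $\theta$ and write $\Lambda=\Lambda(\omega)$.
For a curve $\gamma$ put
$$
\mathcal E(\gamma)=\Lambda\,\tilde\ell(\gamma)-\int_\gamma\theta .
$$
This quantity is nonnegative and additive under concatenation.

\smallskip

{\it Step 2. There is a curve $\gamma\colon[-L,L]\to\Omega$, of unit
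speed for $ds^2$, with $\gamma(0)\in S$ and $\mathcal E(\gamma)=0$.}

Let $0<\lambda<\Lambda$. We claim that some curve $c$ in $\Omega$,
with both endpoints in $\po\Omega$, satisfies
$\int_c\omega>\lambda\tilde\ell(c)$. Otherwise, define $F(x)$ as the
infimum of $\lambda\tilde\ell(c)-\int_c\omega$ over the curves in
$\Omega$ from $\po\Omega$ to $x$. Then $F$ is finite, vanishes on
$\po\Omega$, and satisfies $\|\omega+dF\|\le\lambda$. This
contradicts the definition of $\Lambda$.

Take such curves $c_k\colon[0,\ell_k]\to\Omega$, of unit speed for
$ds^2$, for a sequence $\lambda_k\to\Lambda$. The two metrics are
comparable on $\Omega$ and $\int_{c_k}df=0$, so
$\mathcal E(c_k)=o(\ell_k)$. Since $\omega$ is supported in $S$, the
set $I_k=c_k^{-1}(S)$ has measure at least $c_0\ell_k$, with $c_0>0$
independent of $k$. Also $I_k\subset[L,\ell_k-L]$. By Fubini's
theorem,
$$
\int_{I_k}\mathcal E\big(c_k|_{[t-L,t+L]}\big)\,dt
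\le2L\,\mathcal E(c_k)=o(\ell_k).
$$
Hence there are $t_k\in I_k$ for which the arcs
$c_k|_{[t_k-L,t_k+L]}$ have $\mathcal E\to0$. A subsequence of these
arcs converges uniformly to a curve $\gamma$. The integrals of
$\theta$ converge and length is lower semicontinuous. As
$\mathcal E\ge0$, we conclude that $\mathcal E(\gamma)=0$ and that no
subarc loses length in the limit. This proves Step 2.

\smallskip

{\it Step 3. Conclusion.} Since $\mathcal E\ge0$ and $\theta$ is
closed, $\gamma$ minimizes $\tilde\ell$ in its homotopy class. By
Step 1, a primitive of $\theta$ in $B_j$ is constant on a
$\delta/4$-dense set. Its oscillation in $B_j$ is therefore at most
$\Lambda\delta/2$. If $L$ is large and $\gamma$ meets $K_1$, then
$\gamma$ has a subarc of $\tilde s$-length $\delta$ inside some
$B_j$. Along this subarc the primitive increases by $\Lambda\delta$,
which is impossible. So $\gamma$ does not meet $K_1$.

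It follows that $\kappa>0$ along $\gamma$. Moreover
$\kappa\ge\kappa_0>0$ on $\gamma([-1,1])$, where $\kappa_0$ depends
on $S$ and $K_1$ but not on $L$. Apply Lemma \ref{index} with
$\eta=1$ on $[-1,1]$ and $\eta$ linear on the two remaining
intervals. We get $2\kappa_0\le4/(L-1)$, which is false for large
$L$. \qed
\end{pf}

Call a compact connected smooth domain $D\subset M$ {\it full\/} if
no component of $M-D$ is relatively compact.

\begin{lem}\label{full}
There is a full domain $D_0\supset K$ with the following property.
For every component $E$ of $M-D_0$ and every full domain
$D\supset D_0$, the surface $\po D\cap\ov E$ is connected.
\end{lem}

\begin{pf}
Let $D$ be full and let $M-D$ have $k$ components. Consider the
functions that equal $1$ near infinity in one component and vanish
outside that component. Their differentials span a subspace of
dimension $k-1$ in $H^1_c(M)$, so $k$ is bounded. Since $k$ does not
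decrease when $D$ grows, we can choose $D_0\supset K$ for which $k$
is maximal. Then each $E$ contains exactly one component $E'$ of
$M-D$.

By Proposition \ref{finite}, there are finitely many loops such that
a closed compactly supported $1$-form with zero periods on them has
zero periods on all loops. Enlarge $D_0$ so that its interior
contains these loops. Suppose that $\po E'$ has two components
$\Sigma_1$ and $\Sigma_2$. Since $D$ and $E'$ are connected, some
loop crosses $\Sigma_1$ exactly once. A Thom form of $\Sigma_1$ has
period $\pm1$ on this loop and period zero on the chosen ones. This
is a contradiction. \qed
\end{pf}

The finitely many components of $M-D_0$ will be called the {\it
ends\/} of $M$.

\section{Volume growth and curvature decay of the ends}

Choose the origin of $\re^4$ outside $\phi(M)$ and put $r=|\phi|$.
Since $\Delta r^2=6$,
\begin{equation}\label{power}
\Delta r^{-\alpha}
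=\alpha\,r^{-\alpha-2}\big((\alpha+2)|\nabla r|^2-3\big).
\end{equation}
Fix an end $E$. To find separating surfaces in $E$ we follow Chodosh
and Li \cite{CL2}, who use Gromov's $\mu$-bubbles in the
Gulliver-Lawson metric $r^{-2}ds^2$. The value of the constant below
is important: it is less than $8\pi$.

\begin{prop}\label{bubble}
Every compact subset of $\ov E$ lies in a full domain $D\supset D_0$
such that $\Sigma=\po D\cap E$ satisfies
$$
\int_\Sigma r^{-2}\,d\Sigma\le\frac{20\pi}{3}\,.
$$
\end{prop}

\begin{pf}
The metric $d\hat s^2=r^{-2}ds^2$ is complete, because $r$ grows at
most linearly with arc length. Its scalar curvature $\hat R$ is
related to $R=-|A|^2$ by
$$
(-8\hat\Delta+\hat R)(r^{1/2}f)=r^{5/2}(-8\Delta+R)f .
$$
Apply this to $f=r^{-1/2}$ and to $f=w$. With $v=r^{1/2}w$ and
$\beta=12-10|\nabla r|^2\ge2$, we obtain from \eqref{power}
$$
\hat R=-r^2|A|^2+\beta,\qquad
\frac{\hat\Delta v}{v}=r^2\frac{\Delta w}{w}+\frac\beta8\,.
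$$
Put $\zeta=\frac32\log v$. By Lemma \ref{strict}, in $E$ we have
\begin{equation}\label{spectral}
\tfrac12\hat R-\hat\Delta\zeta-\tfrac23|\hat\nabla\zeta|^2
=\tfrac12\hat R-\tfrac32\frac{\hat\Delta v}{v}
\ge\tfrac5{16}\beta\ge\tfrac58 .
\end{equation}

In the rest of this proof all quantities refer to $d\hat s^2$, and we
omit the hats. Enlarge the given compact set so that it is connected
and contains $\po E$. By smoothing a distance function, choose a
proper function $\rho$ on $\ov E$, bounded below, with
$|\nabla\rho|\le2$. We can arrange that $\rho<-10\pi$ on the given
set and that $\pm10\pi$ are regular values. In the band
$|\rho|<10\pi$ set $h=-\frac15\tan(\rho/20)$. Then
\begin{equation}\label{h}
|\nabla h|\le\tfrac1{50}+\tfrac12h^2 .
\end{equation}
Let $\Omega_0=\{\rho<t_0\}$, where $t_0$ is a regular value near $0$.
Minimize
$$
\int_{\po\Omega\cap E}e^\zeta
-\int_E(\chi_\Omega-\chi_{\Omega_0})\,h\,e^\zeta
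$$
among the sets $\Omega$ of finite perimeter that agree with
$\Omega_0$ outside a compact subset of the band. Since $h\to\pm\infty$
at the two sides of the band, a minimizer exists and has smooth
boundary (\cite{CL3}, Section 3).

Take the component of $D_0\cup\ov\Omega$ that contains $D_0$, and add
the relatively compact components of its complement. The result is a
full domain $D$ containing the given set. By Lemma \ref{full},
$\Sigma=\po D\cap E$ is a single component of $\po\Omega$.

Let $\nu$ be the outer normal of $\Sigma$. Denote by $B$, $H$ and
$K_\Sigma$ its second fundamental form, mean curvature and Gauss
curvature. The first variation gives $H+\zeta_\nu=h$, and the second
gives
$$
0\le\int_\Sigma e^\zeta\Big(|\nabla^\Sigma f|^2+
\big(\nabla^2\zeta(\nu,\nu)-|B|^2-\Ric(\nu,\nu)-h_\nu\big)f^2\Big).
$$
Take $f=e^{-\zeta/2}$ and use
$$
\nabla^2\zeta(\nu,\nu)=\Delta\zeta-\Delta_\Sigma\zeta-H\zeta_\nu,
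\qquad
|B|^2+\Ric(\nu,\nu)\ge\tfrac12R-K_\Sigma+\tfrac34H^2 .
$$
The tangential term $\frac14|\nabla^\Sigma\zeta|^2$ is absorbed by
the gradient term of \eqref{spectral}. We are left with
$$
\int_\Sigma K_\Sigma\ge\int_\Sigma\Big(\tfrac58+\tfrac34H^2
+H\zeta_\nu+\tfrac23\zeta_\nu^2-|\nabla h|\Big).
$$
The quadratic form in $H$ and $\zeta_\nu$ is at least
$\frac12(H+\zeta_\nu)^2=\frac12h^2$. By \eqref{h}, the integrand is
at least $\frac58-\frac1{50}>\frac35$. Since $\Sigma$ is connected,
the Gauss-Bonnet theorem gives $\frac35\Area(\Sigma)\le4\pi$. This is
the assertion, as the area element of $d\hat s^2$ is
$r^{-2}d\Sigma$. \qed
\end{pf}

We return to the metric $ds^2$. Let $\omega_3=4\pi/3$.

\begin{lem}\label{volume}
There is a constant $C$ such that
$$
\Vol\big(E\cap\{r<t\}\big)\le\tfrac53\,\omega_3t^3+C
\qquad\text{for all }t>0.
$$
Moreover, $\phi$ is proper.
\end{lem}

\begin{pf}
Consider the Lipschitz vector field $X=r\nabla r/\max(r,t)^3$. Its
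divergence is $3/t^3$ where $r<t$, and
$3(1-|\nabla r|^2)/r^3\ge0$ where $r>t$. Also $|X|\le r^{-2}$ and
$|X|\le r/t^3$. Integrating over $D\cap E$, with $D$ as in
Proposition \ref{bubble}, we get
$$
\frac3{t^3}\Vol\big(D\cap E\cap\{r<t\}\big)
\le\frac{20\pi}3+\frac1{t^3}\int_{\po E}r .
$$
Letting $D$ exhaust $\ov E$ proves the inequality.

Every intrinsic unit ball of a complete minimal hypersurface of
$\re^4$ has volume at least $\omega_3$. If $\phi$ were not proper,
some set $\{r<t\}$ would contain infinitely many disjoint unit balls.
This contradicts the inequality, because there are finitely many
ends. \qed
\end{pf}

\begin{lem}\label{cone}
On $E$ we have $r|A|\to0$ as $r\to\infty$.
\end{lem}

\begin{pf}
We use the compactness, monotonicity and regularity theorems for
stationary integral varifolds; see \cite{Si}. Let $t_i\to\infty$. By
Lemma \ref{volume}, a subsequence of $t_i^{-1}\phi(E)$ converges to a
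stationary integral varifold $\mathcal C\neq0$ in $\re^4$. By
monotonicity, $\mathcal C$ is a cone and its density is at most $5/3$
at every point.

We first show that $\mathcal C$ is smooth, with multiplicity one,
away from the origin. A tangent cone at a point $x\ne0$ is the
product of a line and the cone over a stationary integral
$1$-varifold in $S^2$. By \cite{AA}, the latter is a finite network
of geodesic arcs. By the density bound, at most three arcs, counted
with multiplicity, issue from each point.

Suppose that three arcs issue from some point. Then an iterated
tangent cone is $Y\times\re^2$, where $Y\subset\re^2$ consists of
three rays at equal angles. This cone is a limit of translated and
rescaled copies of $\phi(E)$ whose boundaries leave every compact
set. By Allard's theorem, the convergence is smooth and of
multiplicity one away from $\{0\}\times\re^2$. Intersect a far member
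of the sequence with the disk $\{|z|\le1\}\times\{y\}$, for a generic
small $y$. The preimage of this disk is a compact $1$-manifold with
exactly three boundary points, which is impossible.

So the network is a great circle of multiplicity one. Allard's
theorem now shows that $\mathcal C$ is the cone over a closed
embedded minimal surface $\Gamma\subset S^3$, and that the
convergence is smooth, with multiplicity one, away from the origin.

It follows that $\mathcal C-\{0\}$ is $\frac13$-stable. Test this
with radial functions on the cone over a component $\Gamma_0$ of
$\Gamma$. Since $1/4$ is the best constant in Hardy's inequality,
$$
\tfrac14\Area(\Gamma_0)\ge\tfrac13\int_{\Gamma_0}|A_{\Gamma}|^2
=\tfrac13\big(2\Area(\Gamma_0)-4\pi\chi(\Gamma_0)\big).
$$
Hence $\chi(\Gamma_0)>0$. A minimal sphere in $S^3$ is an equator
\cite{Al}, and any two equators meet. So $\mathcal C$ is a
hyperplane. The lemma follows, because the convergence is smooth and
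the sequence $t_i$ was arbitrary. \qed
\end{pf}

\begin{prop}\label{decay}
There is a constant $C$ such that $|A|\le Cr^{-2}$ on $M$.
\end{prop}

\begin{pf}
By \eqref{power}, for $\alpha=\frac13$ and $\alpha=\frac23$ we have
$\Delta r^{-\alpha}\le-\frac29r^{-\alpha-2}$. By Lemma \ref{cone},
there is $r_0$ such that $\frac13|A|^2<\frac29r^{-2}$ where
$r\ge r_0$. In that region, the function
$z=C_0r^{-2/3}+\ve r^{-1/3}$ satisfies
$$
\Delta z+\tfrac13|A|^2z<0
$$
for all $C_0,\ve>0$. Choose $C_0$ so that
$|A|^{1/3}\le C_0r^{-2/3}$ on the compact set $\{r\le r_0\}$.

By Lemma \ref{cone} again, $|A|^{1/3}/z$ tends to zero at infinity.
By \eqref{simons}, it has no positive local maximum in $\{r>r_0\}$.
Hence $|A|^{1/3}\le z$ everywhere. Now let $\ve\to0$. \qed
\end{pf}

\section{Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\noindent{\sc Proof of Theorem \ref{thm3}.} Suppose that $M$ is
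$\frac13$-stable outside a compact set. Lemma \ref{volume} and
Proposition \ref{decay} give
\begin{equation}\label{integrals}
\int_M|A|^3\,dM<\infty,\qquad
\int_{\{r<t\}}|A|^{2/3}\,dM=O(t^{5/3}).
\end{equation}
Conversely, if the total curvature is finite, then $\phi$ is proper
and $r|A|\to0$ by \eqref{expansion}. By \eqref{power},
$\Delta r^{-1/2}\le-\frac14r^{-5/2}$. So $M$ is even $1$-stable
outside a compact set.

For the last assertion we use the theorem of Tam and Zhou \cite{TZ}.
It states that a complete $\frac13$-stable minimal hypersurface of
$\re^4$ is a hyperplane or a catenoid, provided that the integral of
$|A|^{2/3}$ over the intrinsic ball of radius $t$ is $o(t^2)$. This
condition follows from \eqref{integrals}. \qed

\bigskip

\noindent{\sc Proof of Theorem \ref{thm1}.} By Lemma \ref{lewy},
$H_3\ne0$ in $M-K$. By Proposition \ref{super}, $M$ is
$\frac13$-stable there. So the total curvature is finite by Theorem
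\ref{thm3}, and the rest of (i) is Anderson's theorem \cite{A}.

To prove (ii), write an end in the form \eqref{expansion}. Along it
$|\nabla r|\to1$. By \eqref{power}, $r^{-7/6}$ is subharmonic far out
in the end, and it tends to zero. The function $w$ of Proposition
\ref{super} is positive and superharmonic there. The maximum
principle gives $w\ge c\,r^{-7/6}$ with $c>0$, and therefore
$$
|A|\ge w^3\ge c^3r^{-7/2}.
$$
If $a$ were zero, \eqref{expansion} would give $|A|=O(r^{-4})$. Hence
$a\ne0$.

Conversely, on an end with $a\neq0$ the principal curvatures are, up
to a common sign,
\begin{equation}\label{limit}
a|x|^{-3}\,(2,-1,-1)+O(|x|^{-4}).
\end{equation}
So $H_3\ne0$ near infinity. \qed

\bigskip

\noindent{\sc Proof of Theorem \ref{thm2}.} Assume that
$H_3\not\equiv0$. By Lemma \ref{lewy}, $H_3$ has no zeros. So the
function $w$ of Proposition \ref{super} and the function
$u=|A|^{1/3}$ are smooth and positive on all of $M$. By
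\eqref{simons} and Proposition \ref{super}, their quotient $\xi=u/w$
satisfies
$$
\dv(w^2\nabla\xi)=w\Delta u-u\Delta w\ge0 .
$$
Let $\eta$ equal $1$ in $\{r\le t\}$ and $0$ in $\{r\ge2t\}$, with
$|\nabla\eta|\le1/t$. Multiply the inequality by $\xi\eta^2$ and
integrate by parts. Using \eqref{integrals}, we get
$$
\int_M\eta^2w^2|\nabla\xi|^2\,dM\le4\int_Mu^2|\nabla\eta|^2\,dM
=O(t^{-1/3}).
$$
Hence $\xi^3=|A|^3/|H_3|$ is constant. By Theorem \ref{thm1} and
\eqref{limit}, this constant is the value taken on the triple
$(2,-1,-1)$.

The characteristic polynomial of $A$ is
$\lambda^3-\frac12|A|^2\lambda-H_3$. It follows that at every point
the principal curvatures are a nonzero multiple of $(2,-1,-1)$. By do
Carmo and Dajczer (\cite{CD}, Theorem 4.2), $\phi(M)$ lies in a
rotation hypersurface. This hypersurface is minimal and not planar,
so it is a catenoid. Since $M$ is complete and the catenoid
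$S^2\times\re$ is simply connected, $\phi$ is an isometry onto
it. \qed

\end{document}
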